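# The dimension of the Bayesian filter for chaotic dynamics and its incomplete collapse onto the unstable manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the dynamics is linear and free of model error, the Kalman filter confines its uncertainty to the unstable-neutral subspace. It is natural to expect that the exact Bayesian filter of a nonlinear chaotic system is likewise confined to an unstable-neutral manifold.

This paper determines how far that is true, for any $C^2$ diffeomorphism with an ergodic measure and for partial observations with Gaussian noise of any size. Without neutral modes the filter is exact dimensional. Its dimension obeys a Ledrappier–Young formula, in which the stable directions carry the entropy of the dynamics minus the information supplied by the observations. With neutral modes the formula holds up to their number, and this margin cannot be reduced. A Kaplan–Yorke bound follows, as does the ensemble size needed at a given resolution. For an observable system the stable contribution vanishes with the noise. It is nevertheless positive at every noise level for all hyperbolic SRB measures and for uniformly hyperbolic attractors of flows, so that exact collapse is false. For uniformly hyperbolic attractors of diffeomorphisms, the exponential rate at which it vanishes is computed exactly.

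## 1. Introduction

### 1.1. Context and objectives

Data assimilation estimates the state of a dynamical system from a stream of partial and noisy observations. The complete solution of this problem is the Bayesian filter, the conditional distribution of the state given the data received so far. Ensemble Kalman filters and particle filters try to represent this distribution with few degrees of freedom. How many are really needed depends on its geometry.

For linear dynamics without model error, that geometry is understood. Bocquet, Gurumoorthy, Apte, Carrassi, Grudzien and Jones [6] proved that the Kalman error covariance collapses onto the unstable-neutral subspace. Its asymptotic rank is therefore at most the number of non-negative Lyapunov exponents. This gave a rigorous basis to assimilation in the unstable subspace [27]. They ended by asking what becomes of this picture for nonlinear dynamics and fully Bayesian conditioning. Later experiments [10] suggested that the size of a particle filter is also set by the unstable-neutral dimension.

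Much of the nonlinear work concerns the accuracy of approximate Gaussian schemes [11, 25, 26]. For the exact filter there are error bounds for small noise [24], bounds on its spread [21], and stability results [23]. The closest work is that of Oljača, Kuna and Bröcker [20]. For uniformly hyperbolic attractors, they showed that the filter approaches a stationary limit which is absolutely continuous in the unstable directions. These results do not describe how the mass is distributed *across* unstable manifolds, which is what collapse is about. A warning comes from Lalley and Nobel [13, 14], who showed that homoclinic pairs prevent exact reconstruction of an orbit from Gaussian observations.

We answer the question of [6] with an exact formula. If $h$ is the entropy of the dynamics and $I$ the information gained per analysis, the dimension of the filter is

$$\sum_{\lambda_i>0}\gamma_i+\sum_{\lambda_i<0}\gamma_i,\qquad\text{where}\quad \sum_{\lambda_i>0}\gamma_i\lambda_i=h,\quad \sum_{\lambda_i<0}\gamma_i|\lambda_i|=h-I,\quad 0\le\gamma_i\le1,$$

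up to the number of zero exponents. No uniform hyperbolicity, mixing or smallness of the noise is assumed. We then show that $h-I$ tends to zero with the noise but, for the main classes of chaotic attractors, never equals zero. For flows the homoclinic argument is not available, and a different mechanism is needed.

Without observations, the formula reduces to the theorems of Ledrappier and Young [16, 17] and of Barreira, Pesin and Schmeling [3]. Their random versions [22, 18] apply to the smoother, which conditions on past and future data and is an invariant measure of a skew product. They do not apply to the filter, which is not such a measure. We use [16, 17, 22] as tools.

### 1.2. Problem formulation

The dynamical and observational models are

$$X_{k+1}=f(X_k),\qquad Y_k=\mathcal H(X_k)+\varepsilon V_k,\qquad k\in\mathbb Z. \tag{1}$$

Here $f$ is a $C^2$ diffeomorphism of a compact $n$-dimensional manifold $M$, viewed as a submanifold of a Euclidean space. A differential equation with an absorbing ball fits this setting after modification outside the ball. The law $\mu$ of $X_0$ is invariant and ergodic. The observation operator $\mathcal H:M\to\mathbb R^d$ is Lipschitz, and $\varepsilon>0$. The $V_k$ are standard Gaussian vectors, independent of each other and of $X_0$. The process $(X_k,Y_k)$ is then stationary and ergodic.

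We write $Y_a^b=(Y_a,\dots,Y_b)$. Let $\mathcal Y$ be the $\sigma$-algebra of all observations, and $\mathcal Y^-$ that of the observations at negative times. The stationary filter is

$$\pi\triangleq\mathbb P(X_0\in\cdot\mid\mathcal Y^-). \tag{2}$$

It is the limit of the forecast distributions of a filter started from $\mu$ in the remote past. Its lower and upper local dimensions, $\underline{\dim}\,\pi(x)$ and $\overline{\dim}\,\pi(x)$, are the lower and upper limits of $\log\pi(B(x,r))/\log r$ as $r\to0$. When both equal one constant almost everywhere, $\pi$ is *exact dimensional* and the constant is denoted $\dim\pi$. For a Gaussian measure this is the rank of the covariance. The analysis distribution has a positive continuous density with respect to $\pi$, so it has the same local dimensions.

The Lyapunov exponents are $\lambda_1\ge\dots\ge\lambda_n$. Of these, $n_+$ are positive and $n_0$ are non-negative. The Kolmogorov–Sinai entropy is $h$. We denote Shannon entropy by $H$ and mutual information by $I(\cdot\,;\cdot)$. The information rate of the observations is

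$$I\triangleq\lim_{T\to\infty}I_T/T,\qquad I_T\triangleq I(X_0;Y_0^{T-1}). \tag{3}$$

The limit exists by subadditivity. By the chain rule, it is also the mean relative entropy of the analysis with respect to the forecast. The letter $C$ denotes constants that may change from line to line.

### 1.3. Outline of the paper

Section 2 computes the entropy left unresolved by the observations. Section 3 derives the bounds on which the dimension formula rests. Section 4 proves that formula and draws its consequences. Section 5 studies the small-noise limit and the failure of exact collapse, first without and then with a neutral mode. Section 6 gives examples and section 7 concludes. The results quoted from ergodic theory are stated in appendix A, and a geometric lemma is proved in appendix B.

## 2. Computation of the residual entropy

For a countable partition $\mathcal P$ of $M$ with finite entropy, let $\zeta_k$ be the cell containing $X_k$. Set

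$$h(\mathcal P)=H(\zeta_0\mid\zeta_{>0}),\qquad h(\mathcal P\mid\mathcal Y)=H(\zeta_0\mid\zeta_{>0},\mathcal Y).$$

The *residual entropy* $\Delta$ is the supremum of $h(\mathcal P\mid\mathcal Y)$, that is, the entropy of $f$ relative to the observations. It is non-decreasing in $\varepsilon$.

Take $\mathcal P$ finite, with cells of diameter at most $\rho$. Then

$$I_T=H(\zeta_0^{T-1})-H(\zeta_0^{T-1}\mid Y_0^{T-1})+I(X_0;Y_0^{T-1}\mid\zeta_0^{T-1}).$$

The last term is at most $C\rho^2T/\varepsilon^2$. To see this, compare the law of the observations with the Gaussian law generated by a fixed orbit with the same itinerary.

The middle entropy is the sum over $k$ of $H(\zeta_k\mid\zeta_{k+1}^{T-1},Y_0^{T-1})$. Each summand is at least $h(\mathcal P\mid\mathcal Y)$, and all but $2m$ of them are at most $H(\zeta_0\mid\zeta_1^m,Y_{-m}^m)$. The latter decreases to $h(\mathcal P\mid\mathcal Y)$ as $m\to\infty$. Hence

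$$0\le I-h(\mathcal P)+h(\mathcal P\mid\mathcal Y)\le C\rho^2/\varepsilon^2. \tag{4}$$

Letting $\mathcal P$ increase to the partition into points gives

$$\Delta=h-I. \tag{5}$$

A second expression uses the smoothing error at precision $\kappa=\varepsilon^{-2}$,

$$E(\kappa)\triangleq\mathbb E\,\big|\mathcal H(X_0)-\mathbb E[\mathcal H(X_0)\mid\mathcal Y]\big|^2,$$

which is non-increasing in $\kappa$. By the identity of Guo, Shamai and Verdú [12], $dI_T/d\kappa$ is half the sum over $0\le k<T$ of the minimum mean square errors of $\mathcal H(X_k)$ given $Y_0^{T-1}$. The average of these errors tends to $E(\kappa)$, by the same comparison with windows of width $2m+1$. Dominated convergence yields

$$I=\frac12\int_0^{\varepsilon^{-2}}E(\kappa)\,d\kappa. \tag{6}$$

## 3. Bounds on the information along a trajectory

Suppose that a variable $W$ takes countably many values given a $\sigma$-algebra $\mathcal G$. Let $\iota(W\mid\mathcal G)$ be minus the logarithm of the conditional probability of the value actually taken. It is non-negative, has mean $H(W\mid\mathcal G)$, and satisfies

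$$\iota(W,W'\mid\mathcal G)=\iota(W\mid\mathcal G)+\iota(W'\mid W,\mathcal G).$$

We write $a_T\lesssim b_T$ when $\limsup_{T\to\infty}(a_T-b_T)/T\le0$ almost surely.

If $q_T$ is a $\mathcal G_T$-measurable probability on the values of $W_T$, then $q_T(W_T)e^{\iota(W_T\mid\mathcal G_T)}$ has mean at most one. Markov's inequality and the Borel–Cantelli lemma give, as in [1],

$$\iota(W_T\mid\mathcal G_T)\lesssim-\log q_T(W_T). \tag{7}$$

We may take for $q_T$ the conditional law given a smaller $\sigma$-algebra. Thus *further conditioning decreases $\iota$* in the sense of $\lesssim$.

Let $\xi^u$ and $\xi^s$ be the partitions into pieces of unstable and stable manifolds of appendix A, point 1. Write $\xi^u_k$ and $\xi^s_k$ for the pieces containing $X_k$. Let $\chi$ be the constant of appendix A, point 4. Let $Z$ be the dyadic cube of side $2^{-\lfloor\chi T\rfloor}$ that contains $X_0$, and put $t=\lfloor\chi T\rfloor\log2$. By points 2, 3 and 8 of that appendix, there are constants $D_u$ and $D_s$ such that, almost surely,

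$$\iota(Z\mid\xi^u_0)/t\to D_u,\qquad \iota(Z\mid\xi^s_0,\mathcal Y)/t\to D_s. \tag{8}$$

**Lemma 1.** *For each $\eta>0$ there is a partition of finite entropy whose past and future itineraries, $U=\zeta_{-T}^{-1}$ and $S=\zeta_0^T$, satisfy*

$$\iota(U\mid\mathcal Y^-)\lesssim\Delta T,\qquad \iota(S)\lesssim hT,\qquad \iota(U\mid\xi^u_0)\lesssim0, \tag{9}$$

$$\iota(U\mid\xi^s_0,\mathcal Y)\gtrsim(\Delta-\eta)T,\qquad \iota(S\mid\xi^u_0)\gtrsim(h-\eta)T, \tag{10}$$

$$\iota(Z\mid U,S)\lesssim(n_0-n_+)\,t. \tag{11}$$

*Moreover, for any discrete functions $W_T$ of $X_0$,*

$$\iota(W_T\mid\xi^u_0,\mathcal Y^-)\gtrsim\iota(W_T\mid\xi^u_0). \tag{12}$$

*Proof.* Refine the partition of appendix A, point 4, by a finite partition so fine that

$$H(\xi^s_{-1}\mid\xi^s_0,\zeta_{-1})\le\eta,\qquad H(\xi^u_1\mid\xi^u_0,\zeta_1)\le\eta. \tag{13}$$

This is possible by martingale convergence, since both entropies equal $h<\infty$ when the cell is omitted. Inequality (11) follows from point 4 and from (7), with $q_T$ uniform on the cubes that meet the set of points with itinerary $(U,S)$.

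For the first bound in (9), apply (7) with

$$q_T=\mathbb P(\zeta_{-m}^{-1})\prod_{k=-T}^{-m-1}\mathbb P(\zeta_k\mid\zeta_{k+1}^{k+m},Y_{k-m}^{k+m}).$$

This involves past observations only. By the ergodic theorem, $-T^{-1}\log q_T$ tends to $H(\zeta_0\mid\zeta_1^m,Y_{-m}^m)$. As $m\to\infty$, this decreases to $h(\mathcal P\mid\mathcal Y)\le\Delta$.

The second bound is the Shannon–McMillan–Breiman theorem. For the third, use instead the factors $\mathbb P(\zeta_k\mid\xi^u_{k+m})$. They are measurable with respect to $\xi^u_0$ when $k+m\le0$, and their rate $H(\zeta_0\mid\xi^u_m)$ tends to zero.

We turn to (10), and first show that $\Delta'\triangleq H(\xi^s_{-1}\mid\xi^s_0,\mathcal Y)$ is at least $\Delta$. We have $H(\xi^s_0\mid\xi^s_T)=hT$, and both pieces are functions of $X_0$. Therefore

$$hT-I_T\le H(\xi^s_0\mid\xi^s_T,Y_0^{T-1})\le T\,H(\xi^s_{-1}\mid\xi^s_0,Y_{-m}^m)+(2m+2)h.$$

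Divide by $T$, then let $T$ and $m$ tend to infinity in that order. By (5), $\Delta'\ge\Delta$. Next, the chain rule gives

$$\iota(U\mid\xi^s_0,\mathcal Y)\ge\iota(\xi^s_{-T}\mid\xi^s_0,\mathcal Y)-\iota(\xi^s_{-T}\mid U,\xi^s_0,\mathcal Y).$$

The first term on the right is the ergodic sum $\sum_{k=-T}^{-1}\iota(\xi^s_k\mid\xi^s_{k+1},\mathcal Y)$, whose rate is $\Delta'$. The second is $\lesssim\eta T$, by (13) and by (7) with the factors $\mathbb P(\xi^s_k\mid\xi^s_{k+1},\zeta_k)$. This proves the first bound in (10). The second follows in the same way, with time reversed and $\mathcal Y$ omitted.

For (12), note that two points of one unstable manifold approach each other exponentially in the past. By the Cameron–Martin theorem, they give equivalent laws to the past observations. Given $\xi^u_0$, the joint law of $X_0$ and the past observations is therefore absolutely continuous with respect to the product of its marginals. Under that conditional product law, the ratio

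$$\mathbb P(W_T\mid\xi^u_0,\mathcal Y^-)\,/\,\mathbb P(W_T\mid\xi^u_0)$$

has mean at most one, so it is eventually below $T^2$ almost surely. By absolute continuity, the same holds under the true law. ∎

## 4. Dimension of the filter: theoretical results

**Theorem 1.** *To each non-zero exponent one can attach a constant $\gamma_i\in[0,1]$ such that*

$$\sum_{\lambda_i>0}\gamma_i\lambda_i=h,\qquad \sum_{\lambda_i<0}\gamma_i|\lambda_i|=h-I, \tag{14}$$

*and such that, with $D=\sum_i\gamma_i$, almost surely and for $\pi$-almost every $x$,*

$$D\le\underline{\dim}\,\pi(x)\le\overline{\dim}\,\pi(x)\le D+n_0-n_+. \tag{15}$$

*The $\gamma_i$ of the positive exponents do not depend on the observations. If no exponent vanishes, the filter is exact dimensional and $\dim\pi=D$.*

We take the $\gamma_i$ from points 2 and 3 of appendix A. Then (14) follows from (5), and $D=D_u+D_s$. The unstable part is thus that of the invariant measure, while the stable part is that of the smoother. What has to be shown is that the filter combines the two.

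By appendix A, point 8, it suffices to bound $\iota(Z\mid\mathcal Y^-)/t$ almost surely.

### 4.1. Lower bound

By (8), (12) and monotonicity under conditioning,

$$\iota(Z\mid\xi^u_0,\mathcal Y^-)\gtrsim D_ut,\qquad \iota(Z\mid\xi^s_0,\mathcal Y^-)\gtrsim D_st. \tag{16}$$

Fix the past observations. Then (16) says that the conditional measures of $\pi$ on $\xi^u$ and $\xi^s$ have lower local dimensions at least $D_u$ and $D_s$. The pieces through a typical point lie in compact parts of its unstable and stable manifolds, whose tangent spaces meet only at zero. Lemma 2 of appendix B applies and gives $\underline{\dim}\,\pi\ge D_u+D_s$ almost everywhere.

### 4.2. Upper bound

The following count adapts the one used for invariant measures in [17]. The chain rule gives

$$\iota(Z\mid\mathcal Y^-)=\iota(Z,U,S\mid\mathcal Y^-)-\iota(U\mid Z,\mathcal Y^-)-\iota(S\mid Z,U,\mathcal Y^-). \tag{17}$$

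By (9) and (11), the first term satisfies

$$\iota(Z,U,S\mid\mathcal Y^-)\lesssim\iota(U\mid\mathcal Y^-)+\iota(S)+\iota(Z\mid U,S)\lesssim(\Delta+h)T+(n_0-n_+)t.$$

In the second term we condition further on the stable piece and on all observations. By (8) and (10),

$$\iota(U\mid Z,\mathcal Y^-)\gtrsim\iota(U\mid Z,\xi^s_0,\mathcal Y)\ge\iota(U\mid\xi^s_0,\mathcal Y)-\iota(Z\mid\xi^s_0,\mathcal Y)\gtrsim(\Delta-\eta)T-D_st.$$

In the third term we condition further on the unstable piece. By (12), and then by (8)–(10),

$$\begin{aligned}
\iota(S\mid Z,U,\mathcal Y^-)&\gtrsim\iota(S\mid\xi^u_0,\mathcal Y^-)-\iota(Z,U\mid\xi^u_0,\mathcal Y^-)\\
&\gtrsim\iota(S\mid\xi^u_0)-\iota(Z\mid\xi^u_0)-\iota(U\mid\xi^u_0)\gtrsim(h-\eta)T-D_ut.
\end{aligned}$$

The terms $\Delta T$ and $hT$ cancel in (17), leaving

$$\iota(Z\mid\mathcal Y^-)\lesssim(D_u+D_s+n_0-n_+)\,t+2\eta T.$$

Since $\eta$ is arbitrary and $\chi$ does not depend on it, Theorem 1 is proved. ∎

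### 4.3. A Kaplan–Yorke bound

Let $\Lambda$ be the piecewise linear function on $[0,n]$ with $\Lambda(j)=\lambda_1+\dots+\lambda_j$ at the integers. Give weight $\gamma_i$ to each non-zero exponent and weight one to each zero exponent. By (14), the weighted sum of the exponents is $I$. The total weight is $s=D+n_0-n_+$. Since the exponents are ordered and the weights lie in $[0,1]$, we have $\Lambda(s)\ge I$. Hence

$$\overline{\dim}\,\pi\le\max\{s\in[0,n]:\Lambda(s)\ge I\}. \tag{18}$$

For $I=0$ this is the Kaplan–Yorke bound on the dimension of $\mu$ [15]. When $I$ reaches the sum of the positive exponents, the right side equals $n_0$, the bound on the asymptotic rank in [6].

### 4.4. Size of an ensemble

Let $\mathcal E_N$ be a set of $N$ states built from the past observations and from independent randomness. For $b>0$, consider the event

$$\operatorname{dist}(X_0,\mathcal E_N)\le N^{-1/b}.$$

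**Corollary.** *If $b<D$, the probability of this event tends to zero as $N\to\infty$, however the ensembles are chosen. If $b>D+n_0-n_+$, it tends to one for independent samples from $\pi$.*

*Proof.* Put $r=N^{-1/b}$. In the first case choose $b<b'<D$. Outside a set of arbitrarily small $\pi$-measure, (15) gives $\pi(B(x,2r))\le(2r)^{b'}$ uniformly for small $r$. Hence $N$ balls of radius $r$ capture at most $N(2r)^{b'}\to0$ of the remaining mass. In the second case $N\pi(B(X_0,r))\to\infty$ almost surely, so $(1-\pi(B(X_0,r)))^N\to0$. ∎

Without neutral modes, resolving the scale $r$ therefore takes $r^{-D+o(1)}$ members.

## 5. Asymptotic behavior of the filter and failure of exact collapse

We now ask whether the stable contribution $D_s$ can vanish. Two conditions will be used.

**Condition 1.** There is a positive exponent, and $h=\sum_{\lambda_i>0}\lambda_i$. Equivalently, $\mu$ is a Sinai–Ruelle–Bowen (SRB) measure [16].

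**Condition 2.** The map $x\mapsto(\mathcal H(f^kx))_{k\in\mathbb Z}$ is injective on a set of full $\mu$-measure. This holds, for instance, when finitely many delays embed the support of $\mu$.

Under Condition 1, the first relation in (14) forces $\gamma_i=1$ for all positive exponents. The second relation then gives

$$n_++\frac{\Delta}{|\lambda_n|}\le D\le n_++\frac{\Delta}{|\lambda_{n_0+1}|}. \tag{19}$$

Everything thus depends on $\Delta$.

### 5.1. Collapse in the small-noise limit

**Theorem 2.** *Under Condition 2,*

$$\Delta=\frac12\int_{\varepsilon^{-2}}^\infty E(\kappa)\,d\kappa, \tag{20}$$

*and $\Delta\to0$ as $\varepsilon\to0$. If Condition 1 also holds, the local dimensions of the filter lie between $n_+$ and $n_0+o(1)$.*

*Proof.* For a finite partition, (4) gives $I\ge h(\mathcal P)-H(\zeta_0\mid Y_{-m}^m)$. Mutual information is lower semicontinuous under weak convergence, so

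$$\limsup_{\varepsilon\to0}H(\zeta_0\mid Y_{-m}^m)\le H(\zeta_0\mid\mathcal H(X_k),\,|k|\le m).$$

By Condition 2, the right side tends to zero as $m\to\infty$. Thus $I\to h$. The claims now follow from (5), (6), (15) and (19). ∎

### 5.2. Residual dimension in the absence of neutral modes

Define the separation of two orbits by the observations as

$$\Gamma(x,x')\triangleq\sum_{k\in\mathbb Z}|\mathcal H(f^kx)-\mathcal H(f^kx')|^2.$$

**Theorem 3.** *Assume Condition 1, and that no exponent vanishes. Then $\dim\pi>n_+$ for every $\varepsilon>0$, and*

$$\dim\pi-n_+\ge e^{-C/\varepsilon^2}\qquad\text{for }\varepsilon\le1.$$

*In particular, the filter almost surely gives zero mass to every unstable manifold.*

*Suppose in addition that $\mu$ is the SRB measure of a transitive, uniformly hyperbolic attractor $\mathcal A$, and that $\Gamma(x,x')>0$ for distinct points of $\mathcal A$. Let $\Gamma_*$ be the infimum of $\Gamma$ over such pairs. Then $0<\Gamma_*<\infty$ and*

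$$\lim_{\varepsilon\to0}\varepsilon^2\log(\dim\pi-n_+)=-\Gamma_*/8. \tag{21}$$

The homoclinic mechanism behind the first part comes from [13, 14]. The second part is an analogue of the free-distance bound for convolutional codes [28].

*Proof.* By (19), it is enough to estimate $\Delta$. Observing the coordinates of the state in addition to $\mathcal H$ can only decrease $\Delta$. We may therefore assume Condition 2.

*Step 1: every set $\mathcal D$ of full measure contains two distinct points with $\Gamma<\infty$.* We use appendix A, point 5. Let $\mathcal K$ be a Pesin block. Let $\mathcal K'\subset\mathcal K$ have positive measure and small diameter, and consist of points $x$ with two properties:

- $\mathcal D$ has full volume in $W^u(x)$;
- $\mathcal K$ has positive volume in each neighborhood of $x$ in $W^u(x)$.

Both properties hold almost everywhere on $\mathcal K$. Choose a disk $B$ in an unstable manifold on which volume-almost every point visits $\mathcal K'$ with frequency $\mu(\mathcal K')$. Then

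$$\limsup_{m\to\infty}\operatorname{vol}(B\cap f^{-m}\mathcal K')>0,\qquad \sup_{x\in\mathcal K}\operatorname{vol}\big(f^{-m}W^u_{\rm loc}(x)\big)\to0.$$

For some $m$, the set $f^mB\cap\mathcal K'$ therefore contains points $x$ and $x'$ with $x$ outside the closed disk $W^u_{\rm loc}(x')$. They lie on the same global unstable manifold.

For $z\in\mathcal K\cap W^u_{\rm loc}(x)$ near $x$, let $z'$ be the intersection of $W^s_{\rm loc}(z)$ with $W^u_{\rm loc}(x')$. Then $z'\ne z$. This holonomy is absolutely continuous, so $z$ and $z'$ can both be taken in $\mathcal D$. They share a stable and an unstable manifold, and hence $\Gamma(z,z')<\infty$.

*Step 2: lower bound on $\Delta$.* Let $\Gamma_\mu$ be the supremum, over sets $\mathcal D$ of full measure, of the infimum of $\Gamma$ on distinct pairs in $\mathcal D$. The supremum is attained, as one sees by intersecting a maximizing sequence. By step 1 it is finite.

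Let $R_\kappa(x)$ be the mean square error of the estimator $\mathbb E[\mathcal H(X_0)\mid\mathcal Y]$ when $X_0=x$. Its $\mu$-average is $E(\kappa)$. Suppose that $E(\kappa_j)\le e^{-c\kappa_j}$ along a sequence $\kappa_j\ge j$, and let $c'<c$. By the Borel–Cantelli lemma, the following holds on a set of full measure:

$$\text{for each }k,\qquad R_{\kappa_j}(f^kx)\le e^{-c'\kappa_j}\quad\text{for all large }j.$$

Take $x$ and $x'$ in this set with $0<\Gamma(x,x')<\infty$, and a time $k$ at which $\mathcal H(f^kx)\neq\mathcal H(f^kx')$. The estimator at time $k$ yields a test between $x$ and $x'$ whose error probabilities are $O(e^{-c'\kappa_j})$.

The two laws of the observations are Gaussian shifts at distance $\sqrt{\kappa\Gamma(x,x')}$. The error probabilities of any test therefore sum to at least $e^{-\kappa\Gamma(x,x')/8+o(\kappa)}$. Hence $8c'\le\Gamma(x,x')$, and so $8c\le\Gamma_\mu$.

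Equation (20) gives $\Delta\ge\frac12E(\varepsilon^{-2}+1)$. We conclude that

$$\liminf_{\varepsilon\to0}\varepsilon^2\log\Delta\ge-\Gamma_\mu/8>-\infty. \tag{22}$$

Since $\Delta$ is non-decreasing in $\varepsilon$, the first part of the theorem follows.

*Step 3: in the uniformly hyperbolic case, $\Gamma_\mu=\Gamma_*>0$.* Fix a small $\rho$ as in appendix A, point 6. Let $\Gamma_m$ be the minimum of

$$\sum_{|k|\le m}|\mathcal H(f^kx)-\mathcal H(f^kx')|^2$$

over $x,x'\in\mathcal A$ with $|x-x'|\ge\rho$. By compactness and expansivity, $\Gamma_m$ increases to $\Gamma_*$, and $\Gamma_*>0$. Clearly $\Gamma_*\le\Gamma_\mu$.

Now take distinct $x,x'\in\mathcal A$ with $\Gamma(x,x')<\infty$. Their distance exceeds $\rho$ at only finitely many times, so $x'$ is a transverse intersection of $W^u(x)$ and $W^s(x)$. This intersection persists. Each $z\in\mathcal A$ near $x$ has a partner $z'\in W^u(z)\cap W^s(z)$ near $x'$. The tails of the series are uniformly exponentially small, so $\Gamma(z,z')\to\Gamma(x,x')$ as $z\to x$.

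Along an unstable manifold, the map $z\mapsto z'$ is a stable holonomy. The support of $\mu$ is $\mathcal A$. As in step 1, we can thus take $z$ arbitrarily near $x$, with $z$ and $z'$ in any given set of full measure. Hence $\Gamma_\mu\le\Gamma_*$.

*Step 4: upper bound on $\Delta$.* Let $\ell(x)$ be the likelihood of $Y_0^{T-1}$ when $X_0=x$. Let $J_T$ be the logarithm of the unstable Jacobian of $f^T$. Then

$$hT-I_T=\mathbb E\log\frac{\int\ell\,d\mu}{e^{-J_T(X_0)}\,\ell(X_0)}.$$

Let $\mathcal N\subset\mathcal A$ be a maximal set whose orbits are pairwise more than $2\rho$ apart at some time in $[0,T)$. The corresponding Bowen balls of radius $2\rho$ cover $\mathcal A$. By appendix A, point 6, the ball around $x'$ has measure at most $Ce^{-J_T(x')}$. On all these balls, the oscillation of $\log\ell$ is bounded by one random variable whose mean is bounded in $T$.

Let $\Gamma^T$ be the part of $\Gamma$ coming from the times in $[0,T)$. We have

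$$\mathbb E\big[(\ell(x')/\ell(X_0))^{1/2}\mid X_0\big]=e^{-\kappa\Gamma^T(X_0,x')/8}.$$

The inequality $\sum a_i\le(\sum\sqrt{a_i})^2$ and Jensen's inequality give

$$hT-I_T\le O(1)+2\,\mathbb E\log\sum_{x'\in\mathcal N}e^{(J_T(X_0)-J_T(x'))/2-\kappa\Gamma^T(X_0,x')/8}. \tag{23}$$

For $x'\in\mathcal N$, let $F$ be the set of times in $[0,T)$ at which $|f^kx'-X_k|>\rho$. Hölder continuity and point 6 give $|J_T(X_0)-J_T(x')|\le C(|F|+1)$.

At most $C^{|F|}$ points of $\mathcal N$ have a given $F$. Indeed, two such points that visit the same cells of diameter $\rho$ at the times in $F$ stay within $2\rho$ throughout, and so coincide.

Choose a maximal subset $F'$ of $F\cap[m,T-m)$ whose elements are more than $2m$ apart. Then $\Gamma^T\ge|F'|\,\Gamma_m$. Moreover, $F$ lies in a set of at most $(4m+1)|F'|+2m$ times determined by $F'$. The sum in (23) is therefore at most

$$C_m\sum_{F'}\big(C_me^{-\kappa\Gamma_m/8}\big)^{|F'|}\le C_m\big(1+C_me^{-\kappa\Gamma_m/8}\big)^T,$$

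with $C_m$ independent of $\kappa$ and $T$. Thus $\Delta\le2C_me^{-\kappa\Gamma_m/8}$ for every $m$. Together with (22), this proves (21). ∎

### 5.3. Residual dimension in the presence of a neutral mode

In a flow, an orbit that leaves another and later rejoins it generally comes back with a time lag. The lag persists, and an infinite record of observations detects it however small it is. One might hope that the neutral mode restores exact collapse in this way. It does not.

**Theorem 4.** *Let $f$ be the time-one map of a $C^2$ flow $\varphi^t$. Let $\mu$ be the SRB measure of a transitive, uniformly hyperbolic attractor other than an equilibrium or a periodic orbit, and suppose that $\mu$ is ergodic for $f$. Then $\Delta>0$ for every $\varepsilon>0$. The filter almost surely gives zero mass to every unstable-neutral manifold $\bigcup_t\varphi^tW^u(x)$ of the attractor.*

The proof finds detours with lag of order $\beta$ that are available with frequency about $\beta$. Such a lag goes unnoticed for a time $\beta^{-2}$, during which about $\beta^{-1}$ detours are available. The entropy of this choice exceeds the cost of taking one detour.

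*Proof.* We use the symbolic model of appendix A, point 7, with its notation $\nu$, $R$, $\Pi$, $\theta$ and $g$. For sequences differing in finitely many places, define

$$\operatorname{lag}(\omega,\omega')\triangleq\sum_{i\in\mathbb Z}\big[R(\sigma^i\omega')-R(\sigma^i\omega)\big].$$

Consider the replacement of a word $w$ by another word with the same length and the same end symbols. Changing the symbols more than $L$ places away from $w$ changes the lag by at most $C_w\theta^{L/2}$. Indeed, a term at distance $p$ from $w$ changes by at most $C\min(\theta^p,\theta^{L-p})$.

*Step 1: a replacement with small lag.* Fix $0<\tau\le1$. Take distinct words $b,b'$ of equal length and a long word $v$, all beginning and ending with one fixed symbol. Concatenating at that symbol, put

$$a=vbvvb'v,\qquad a'=vb'vvbv.$$

The two substitutions that turn $a$ into $a'$ are inverse to each other and occur in the same context of length $|v|$. If $v$ is long enough, replacing $a$ by $a'$ therefore has lag at most $\tau$ in absolute value, in every sequence. Below, $C_a$ denotes constants that depend on $a$ but not on $L$. The constants $C$ depend on neither.

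*Step 2: frequent replacements with much smaller lag.* Let $L$ be large and put $\beta=\theta^{L/2}$. A *cell* is a word of length $2L+|a|$. To a cell with $a$ at its center, assign as nominal lag the lag of $a\to a'$ in one fixed extension. To the same cell with $a'$ at its center, assign the opposite value. Actual lags are within $C_a\beta$ of the nominal ones.

A *block* consists of two cells, each followed by a gap of $g$ symbols. Its length is at most $5L$. It is *active* if the centers of its cells are $a$ and $a'$, in this order, and the nominal lags sum to at most $\beta$ in absolute value. *Flipping* an active block means exchanging these two centers. The resulting lag is at most $C_a\beta$ in absolute value.

Cut $[-\tau,\tau]$ into at most $3/\beta$ intervals of length at most $\beta$. Let $p_j$ be the measure of the cells centered on $a$ whose nominal lag lies in the $j$th interval. Then $\sum_jp_j=\nu[a]$. By (A1), the corresponding cells centered on $a'$ have measure at least $p_j/C_a$. By (A2) and the Cauchy–Schwarz inequality, a block is active with probability at least

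$$\frac1{C_a}\sum_jp_j^2\ge\frac{\beta}{C_a},$$

even conditionally on the cells of the preceding blocks.

Collect consecutive blocks into *groups* of $G$ symbols, with $\beta^{-2}\le G\le2\beta^{-2}$. Comparison with a binomial variable shows that, with probability at least $1/2$, a group contains at least

$$A\triangleq1/(C_aL\beta)$$

active blocks. Call such a group *rich*. Since $\nu$ is mixing, the asymptotic proportion of rich groups is almost surely at least one half.

*Step 3: a bound on $I_T$.* Let $P$ be a probability on a finite set of labels $c$, each carrying a signal $(c_k)_{0\le k<T}$ in $\mathbb R^d$. Let $Q$ be any law on the labels that depends on the true orbit but not on the noise.

The information $I_T$ is at most the mean relative entropy of the law of $Y_0^{T-1}$ given $X_0$ with respect to any fixed law. Take for that law the $P$-mixture of Gaussians centered at the signals. Jensen's inequality then gives, with $c$ drawn from $Q$,

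$$I_T\le\mathbb E\Big[\log Q(c)-\log P(c)+\frac1{2\varepsilon^2}\sum_{k<T}|\mathcal H(X_k)-c_k|^2\Big]. \tag{24}$$

Take $K=JG$ symbols and $T=\lfloor K\bar R\rfloor$, where $J\to\infty$. Fix an extension $\omega(w)$ of each admissible word $w$ of length $K$. A label consists of such a word and of offsets $o_0,o_1,\dots,o_{\lfloor T/G\rfloor}\in\beta\mathbb Z$ satisfying

$$|o_0|\le C_a,\qquad|o_{l+1}-o_l|\le C_a\beta.$$

Its signal is

$$c_k=\mathcal H\big(\varphi^{k+o_l}\,\Pi(\omega(w))\big)\qquad\text{for }lG\le k<(l+1)G.$$

Let $P$ give weight $\nu[w]$ to the word and be uniform on the offsets. There are at most $\beta^{-1}C_a^{J+1}$ offset sequences.

*Step 4: choice of $Q$.* Write the true state as $X_0=\varphi^u\Pi(\omega)$, and let $w=\omega_0\cdots\omega_{K-1}$. In each rich group, flip one active block chosen uniformly and independently. Call the resulting word $w'$, and put $\omega'=\omega(w')$. Different choices give different words. By (A1),

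$$-\log\nu[w']\le-\log\nu[w]+C_a(J+1).$$

It remains to choose the offsets. For $0\le i<K$, let

$$B_i=\sum_{0\le j<i}\big[R(\sigma^j\omega')-R(\sigma^j\omega)\big].$$

Let $d_i$ be the distance from $i$ to the modified words or to the complement of $[0,K)$. If time $k$ falls in the $i$th return of the true orbit, then

$$\big|\varphi^{k+o}\Pi(\omega')-X_k\big|\le C\big(|o-u-B_i|+\theta^{d_i}\big)\qquad\text{for every }o. \tag{25}$$

Perform the replacements one at a time. Each contributes its full lag to $B_i$ once $i$ has passed it, up to an exponentially small tail. Hence $B_i=\bar B_i+e_i$, where:

- $|\bar B_0|\le C_a$, and $\bar B_i$ jumps only at the ends of flipped blocks, each time by at most $C_a\beta$;
- $|e_i|\le C_a\theta^{d_i}+\tau\,\mathbf 1\{i\text{ lies in a flipped block}\}$.

A time window of length $G$ meets at most $C$ groups. We may therefore take for $o_l$ the point of $\beta\mathbb Z$ nearest to the value of $u+\bar B_i$ at the start of the $l$th window. After the last return we keep the offsets constant. These offsets are admissible, and they stay within $C_a\beta$ of $u+\bar B_i$ throughout each window.

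The expected number of times $k<T$ beyond the $K$th return is $o(K)$, by the ergodic theorem. Squaring and summing (25), and using $\beta^2G\le2$, we obtain

$$\mathbb E\sum_{k<T}|\mathcal H(X_k)-c_k|^2\le J\big(C_a+C\tau^2L\big)+o(K).$$

*Step 5: conclusion.* We have $\mathbb E[-\log\nu[w]]=hT+o(K)$ and $\mathbb E\log Q(c)\le-\frac J2\log A+o(K)$. Substitution in (24) gives

$$I_T\le hT+J\Big[C_a(1+\varepsilon^{-2})+C\varepsilon^{-2}\tau^2L+\tfrac12\log L-\tfrac L4\log\tfrac1\theta\Big]+o(K).$$

First choose $\tau$ so that $C\varepsilon^{-2}\tau^2<\frac18\log(1/\theta)$. This fixes $a$. Then choose $L$ so large that the bracket is negative. Since $J/T$ has a positive limit, $I<h$.

Thus $\Delta>0$, and $D_s>0$ by (14). By (16), the conditional measures of $\pi$ on stable pieces have no atoms. An unstable-neutral manifold is transverse to the stable manifolds and has complementary dimension. It therefore meets each of them in a countable set, and so has zero mass. ∎

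## 6. Examples

**Example 1: A horseshoe.** Take an affine horseshoe with two branches and its symmetric Bernoulli measure. Let $\mathcal H=\pm1$ on the two branches. Then $I$ is the information $c(\varepsilon)$ carried by a fair sign through Gaussian noise. Under the filter the symbols are independent: the future ones are fair, and each past one follows its own posterior. The law of large numbers gives

$$\dim\pi=\frac{\log2}{\lambda_1}+\frac{\log2-c(\varepsilon)}{|\lambda_2|},$$

in agreement with Theorem 1.

**Example 2: Attractors on surfaces.** For an SRB measure on a surface, such as those of Anosov maps or of the Hénon attractors in [5], the formula is explicit:

$$\dim\pi=1+\frac{\lambda_1-I}{|\lambda_2|}>1.$$

Without information this is the Kaplan–Yorke dimension of the attractor. Under Condition 2 it decreases to one as $\varepsilon\to0$, but it never reaches one.

**Example 3: A neutral mode.** Take the product of a weakly mixing system without zero exponents and an irrational rotation. If the angle is not observed, the filter is the product of the original filter with Lebesgue measure. If its sine and cosine are observed with independent noise, the past determines the angle, and the second factor is a point mass. The quantities $h$, $I$ and $D$ are the same in both cases. Both ends of (15) are therefore attained.

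## 7. Conclusion

For nonlinear deterministic dynamics, the rank of the Kalman covariance is replaced by the dimension of the Bayesian filter. Along unstable directions the filter keeps the dimension of the invariant measure. Along stable directions it keeps a dimension determined by the entropy that the observations fail to resolve. For an observable SRB measure, this explains why the unstable-neutral dimension governs the size of an ensemble when the noise is small, as observed in [10]. The collapse found in [6] is recovered in that limit, but it fails at every positive noise level for the attractors of Theorems 3 and 4.

Several questions remain open. Theorem 1 does not identify the contribution of the neutral modes within their allowed range. Theorem 4 is proved only for uniformly hyperbolic flows, and so does not cover the Lorenz models. When there are several distinct negative exponents, we do not know whether (18) is typically an equality. Finally, it would be valuable to design ensemble methods whose cost matches the bound of section 4.4.

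## Appendix A. Results from smooth ergodic theory

We write $W^u(x)$ and $W^s(x)$ for the manifolds of points that approach the orbit of $x$ exponentially in the past and in the future. They reduce to $\{x\}$ if there is no exponent of the corresponding sign.

**1. Subordinate partitions** [16, Lemma 3.1.1 and Corollary 5.3]. There is a measurable partition $\xi^u$ with the following properties. For almost every $x$, the piece $\xi^u(x)$ is a relatively compact neighborhood of $x$ in $W^u(x)$. The $\sigma$-algebras generated by the $\xi^u_k$ increase to that of $X_0$ as $k\to\infty$. Finally, $H(\xi^u_1\mid\xi^u_0)=h$. Applying this to $f^{-1}$ gives $\xi^s$.

**2. Unstable dimension** [17]. The conditional measures of $\mu$ on $\xi^u$ are exact dimensional. Their dimension is $D_u=\sum_{\lambda_i>0}\gamma_i$, where the constants $\gamma_i\in[0,1]$ satisfy $\sum_{\lambda_i>0}\gamma_i\lambda_i=h$. For a repeated exponent, we share its partial dimension equally among the repetitions.

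**3. The random version** [22]; see also [18]. Point 2 holds for an ergodic invariant measure of a stationary composition of $C^2$ diffeomorphisms with integrable logarithmic $C^2$ norms. The measure $\mu$ is replaced by the sample measures, and $h$ by the entropy relative to the base.

We apply this to the inverse of the skew product $(y,x)\mapsto(\text{shift}(y),f(x))$, with the joint law of the observations and $X_0$. The sample measures are $\mathbb P(X_0\in\cdot\mid\mathcal Y)$, and the relative entropy is $\Delta$. Thus $\mathbb P(X_0\in\cdot\mid\xi^s_0,\mathcal Y)$ is exact dimensional, with

$$D_s=\sum_{\lambda_i<0}\gamma_i,\qquad \gamma_i\in[0,1],\qquad\sum_{\lambda_i<0}\gamma_i|\lambda_i|=\Delta.$$

If the base is required to be the sequence of maps itself, take the product of $f$ with circle diffeomorphisms that encode $Y_k$ and agree near a common repelling fixed point. Placing the circle coordinate at that point changes neither the stable manifolds nor the relative entropy.

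**4. Itineraries determine the non-neutral coordinates.** There are a partition of finite entropy and a constant $\chi\in(0,1]$ with the following property. For almost every $x$, all large $T$ and all $r\in[2^{-\chi T},1]$, the points with the same itinerary as $x$ on $[-T,T]$ can be covered by $C(x)\,r^{-(n_0-n_+)}$ balls of radius $r$.

This is a standard consequence of [16, section 2], and we recall the argument. Use the Lyapunov charts of [16], with a small parameter $\eta_0$ and the maximum norm over the unstable, neutral and stable components. The chart at $x$ contains a ball of radius $l(x)^{-2}$, where $l\ge1$ changes by at most a factor $e^{\eta_0}$ per step. In these charts, $f$ and $f^{-1}$ are within Lipschitz distance $\eta_0$ of block diagonal linear maps.

Choose a set $\{l\le l_0\}$ of positive measure, with return time $n_*$. Put

$$\psi=l_0^{-2}\big(e^{2\eta_0}\max(1,\operatorname{Lip}f)\big)^{-n_*}$$

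on this set, and $\psi=1/2$ elsewhere. By Kac's formula, $\log\psi$ is integrable. Mañé's lemma [19] then provides a partition of finite entropy whose cell at $x$ has diameter at most $\psi(x)$.

For large $T$, the orbit of $x$ visits $\{l\le l_0\}$ between times $-T$ and $-T/2$. Points with the same itinerary therefore remain in its charts from time $-T/2$ to time $T$. Let $v$ be the difference of two such points at time zero. If the unstable component of $v$ is the largest, it remains so and grows by a fixed factor at each step. Then $v$ is exponentially small in $T$. The same holds in reverse time for the stable component. Hence

$$|v|\le\max\big(|v^{\rm neutral}|,\,C\,2^{-\chi T}\big)$$

for some $\chi>0$. Cutting the neutral coordinates into cubes of side $r$ gives the covering.

**5. SRB measures and Pesin blocks.** Under Condition 1, the conditional measures on $\xi^u$ are equivalent to volume [16, Theorem A and Corollary 6.1.4]. A set of full measure therefore has full volume in $W^u(x)$ for almost every $x$.

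If no exponent vanishes, there are compact sets of positive measure, called Pesin blocks, on which the local stable and unstable disks have uniform size, vary continuously, and contract uniformly in the future and the past respectively. The stable holonomy between unstable disks through nearby points of a block is absolutely continuous [2].

**6. Uniformly hyperbolic attractors** [8]. For small $\rho$ there are $C$ and $\theta<1$ with the following properties. Two orbits in $\mathcal A$ that stay within $2\rho$ on a time interval $[a,b]$ are within $C\theta^{\min(k-a,\,b-k)}$ at time $k$. The function $J_1$ is Hölder, with mean $h$. The SRB measure has support $\mathcal A$. It gives mass at most $Ce^{-J_T(x)}$ to the Bowen ball of points that stay within $2\rho$ of the orbit of $x$ on $[0,T)$.

**7. Uniformly hyperbolic flows** [7, 8, 9]. There are a mixing subshift of finite type with shift $\sigma$, a Gibbs measure $\nu$ for a Hölder potential, a return time $R>0$ with mean $\bar R$, and a map $\Pi$ into the attractor, such that

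$$\Pi(\sigma\omega)=\varphi^{R(\omega)}\Pi(\omega).$$

If two sequences agree on $[-k,k]$, their values of $R$ and of $\Pi$ differ by at most $C\theta^k$, for some $\theta<1$. A point with law $\mu$ is $\varphi^u\Pi(\omega)$, where $\omega$ has density $R/\bar R$ with respect to $\nu$ and $u$ is uniform on $[0,R(\omega))$. The entropy of $\nu$ is $h\bar R$. The Gibbs property implies:

- **(A1)** If two admissible words of equal length differ in $k$ places, the ratio of their measures is at most $C^{k+1}$.
- **(A2)** There is a $g$ such that $\nu(B\cap B')\ge\frac12\nu(B)\nu(B')$ whenever the coordinates determining $B$ precede those determining $B'$ by at least $g$ places.

**8. Balls and cubes.** For a probability measure $m$ on a Euclidean space, local dimensions can be computed almost everywhere with the dyadic cubes $Q_j(x)$ of side $2^{-j}$. Indeed, $Q_j(x)$ lies in a ball of comparable radius centered at $x$. Conversely, the ratio $m(B(x,2^{-j}))/m(Q_j(x))$ has bounded mean, so it is eventually below $j^2$ almost everywhere.

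## Appendix B. Transverse families of conditional measures

For invariant measures, the inequality below is due to [3] in the hyperbolic case and to [4] in the presence of zero exponents. The filter requires a version that uses no invariance. The proof is the elementary count of intersections between two transverse families of tubes, familiar from bilinear Kakeya estimates.

**Lemma 2.** *Let $m$ be a probability measure on a Euclidean space, and let $\xi$ and $\xi'$ be measurable partitions. Assume the following for almost every $x$.*

1. *There are subspaces $E(x)$ and $E'(x)$, measurable in $x$ and meeting only at zero, such that $\operatorname{dist}(y-x,E(x))=o(|y-x|)$ as $y\to x$ within $\xi(x)$, and likewise for $\xi'$ and $E'$.*
2. *The conditional measures on $\xi(x)$ and $\xi'(x)$ have lower local dimensions at $x$ at least $a$ and $b$.*

*Then $m$ has lower local dimension at least $a+b$ almost everywhere.*

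*Proof.* Fix $a'<a$ and $b'<b$. Up to a null set, the space is a countable union of sets $G$ with two properties.

First, for $x\in G$ and $j\ge j_0(G)$, the two conditional measures give $Q_j(x)$ mass at most $2^{-ja'}$ and $2^{-jb'}$.

Second, there is a $c>0$ such that

$$|(p-p')-(q-q')|\ge c\,|p-p'| \tag{26}$$

whenever $p,p'\in G$ lie in one piece of $\xi$ and $q,q'\in G$ lie in one piece of $\xi'$. To arrange this, take $G$ of small diameter, with $E$ and $E'$ nearly constant on it and with assumption 1 holding uniformly. The two kinds of chords then lie in closed cones that meet only at zero.

For a cube $Q$ of generation $j\ge j_0$, let $A_Q$ be the set of pieces of $\xi$ whose conditional measure charges $Q\cap G$. Define $A'_Q$ similarly for $\xi'$. If $\hat m$ and $\hat m'$ are the quotient measures, then

$$m(Q\cap G)\le2^{-ja'}\hat m(A_Q),\qquad m(Q\cap G)\le2^{-jb'}\hat m'(A'_Q).$$

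By (26), the cubes $Q$ for which a given pair of pieces belongs to $A_Q\times A'_Q$ lie within $C2^{-j}$ of one another. Their number is therefore bounded. Multiplying the two inequalities and summing over $Q$ gives

$$\int_Gm(Q_j(x)\cap G)\,dm(x)=\sum_Qm(Q\cap G)^2\le C\,2^{-j(a'+b')}.$$

By the Borel–Cantelli lemma, for almost every $x\in G$ and all large $j$,

$$m(Q_j(x)\cap G)\le j^2\,2^{-j(a'+b')}.$$

By martingale convergence, $m(Q_j(x)\cap G)/m(Q_j(x))\to1$ almost everywhere on $G$. Letting $a'\uparrow a$ and $b'\uparrow b$ proves the lemma. ∎
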